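\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bM}{\mathbb M}
\newcommand{\bS}{\mathbb S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\hL}{\widehat L}
\newcommand{\hCH}{\widehat{\mathrm{CH}}}
\newcommand{\hdeg}{\widehat{\deg}}
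\newcommand{\Ar}{\mathrm{Ar}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\Ht}{\mathrm{Ht}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\act}{\mathrm{act}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Arithmetic standard conjectures for flag varieties]
{Arithmetic standard conjectures for flag varieties \\ and weighted limits on the Pl\"ucker cone}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
In this paper, we prove the arithmetic hard Lefschetz and Hodge index conjectures of Gillet--Soul\'e, in every codimension, for every flag scheme $G/P$ over $\Z$ and every ample line bundle on it. The metric may be the standard one, or any arithmetically ample metric of positive curvature that is invariant under the compact torus. We bound the arithmetic Hodge--Riemann form from below by a plurisubharmonic function on a space of linear sections, and we compute the leading term of this function by rescaling the Pl\"ucker cone with weights.
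\end{abstract}

\section{Introduction}

The \emph{arithmetic standard conjectures} of Gillet--Soul\'e \cite{GS2} predict that the hard Lefschetz theorem and the Hodge--Riemann inequalities hold for the arithmetic Chow groups of a regular projective scheme over $\Z$. The Hodge index inequality is due to Faltings \cite{Fa} and Hriljac \cite{Hr} for arithmetic surfaces, and to Moriwaki \cite{Mo} in codimension one. In higher codimension the conjectures are tied to the positivity of Beilinson--Bloch heights (see \cite{Zh}), and few cases are known. K\"unnemann \cite{Ku} proved them for projective spaces. K\"unnemann--Maillot \cite{KM} and Takeda \cite{Ta} proved them for cellular schemes after the metric is multiplied by a sufficiently small constant. Kresch--Tamvakis \cite{KT} settled the Grassmannians of $2$-planes with their standard metric by estimating Racah polynomials, and they pointed out that their criterion does not suffice for general Grassmannians. Our goal is to prove the conjectures for all flag schemes, of any Lie type and with any polarization, without scaling the metric.

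One step of the method resembles an idea of Abe--Matsumura \cite{AM}. They study weighted Grassmannians by moving to the affine Pl\"ucker cone, where the hyperplane class becomes a torus parameter and the weights can be changed freely. They compute there with the Pieri rule and then return to the quotient. We also pass to the cone. On the cone the Pl\"ucker coordinates are functions, and each of them cuts out the boundary of a Schubert cone; this is the geometric form of the Pieri rule. We rescale these functions with widely separated weights and show that the limit is a Tate motive over $\Z$. Since $\Z$ has no unit of infinite order, a certain limit height must vanish, and the maximum principle turns this vanishing into positivity.

We now state the results. Let $\cX=G/P$ be a flag scheme over $\Z$ of relative dimension $n$, and let $X=\cX(\C)$. Let $L$ be an ample line bundle on $\cX$ with a smooth, conjugation invariant hermitian metric. \emph{Throughout the paper, its curvature form $\omega$ is assumed to be positive.} Write $\hL$ for its arithmetic first Chern class. In the form given in \cite[\S5.3]{So} and \cite[Conjecture 1]{KT}, the conjectures assert the following for $2p\le n+1$.
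\begin{itemize}
\item[(HL)] The map $\hL^{n+1-2p}:\hCH^p(\cX)_\R\to\hCH^{n+1-p}(\cX)_\R$ is bijective.
\item[(HI)] If $0\neq x\in\hCH^p(\cX)_\R$ and $\hL^{n+2-2p}x=0$, then $(-1)^p\,\hdeg(x^2\hL^{n+1-2p})>0$.
\end{itemize}

In Section \ref{sec-flag}, we attach a number $q(\alpha)$ to each primitive class $\alpha\in H^{2p}(X,\R)$, using a lift of $\alpha$ with harmonic curvature.

\vspace{0.1in}
\noindent{\bf Proposition A} (Proposition \ref{reduction}). If the quadratic form $q$ is positive definite for all $p\le n/2$, then (HL) and (HI) hold.
\vspace{0.1in}

Let $\varphi_v$ be the extremal Pl\"ucker coordinates of $L$, and let $f_d$ be the sum of those of length $d$. Put $k=n-2p$. A generic matrix $c$ of size $(k+1)\times(n+1)$ gives sections $s_j=\sum_d c_{jd}f_d$, and $\alpha$ is homologically trivial on their common zero locus. In Section \ref{sec-heights}, we define its height $h_\alpha(c)$ there.

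\vspace{0.1in}
\noindent{\bf Proposition B} (Propositions \ref{cutting}, \ref{psh}). The function $h_\alpha$ is plurisubharmonic, and $q(\alpha)\ge h_\alpha(c)$ whenever all $s_j$ have norm at most one.
\vspace{0.1in}

In Section \ref{sec-motives}, we pass to the cone and study a weighted degeneration of these linear sections. Its effect on heights is worked out at the start of Section \ref{sec-final}.

\vspace{0.1in}
\noindent{\bf Proposition C} (Propositions \ref{tate limit}, \ref{limit height}). For rational $\alpha$, there are a matrix $c(t)$ whose entries are powers of $t$, and a real number $\kappa$, such that $h_\alpha(c(t))-\kappa\log|t|\to0$ as $t\to0$.
\vspace{0.1in}

These combine to give the main result. Let $\theta_\alpha$ be the harmonic form of class $\alpha$.

\vspace{0.1in}
\noindent{\bf Theorem D} (Theorem \ref{main}). Suppose that $\|\varphi_v\|\le1$ on $X$ for every $v$. Then (HL) and (HI) hold in every codimension. More precisely, for each nonzero primitive class $\alpha$,
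\[
q(\alpha)\ \ge\ (-1)^p\int_X\bigl(-\log\max_v\|\varphi_v\|^2\bigr)\,\theta_\alpha^2\,\omega^{n-2p}\ >\ 0.
\]

\vspace{0.05in}
\noindent{\bf Corollary E} (Corollary \ref{invariant}). (HL) and (HI) hold for the standard metric on every ample line bundle on $G/P$. They also hold for every arithmetically ample metric that is invariant under the compact torus.
\vspace{0.1in}

We make no claim about arithmetically ample metrics for which some $\varphi_v$ has supremum norm greater than one. Section \ref{sec-final} ends with two examples.

\section{Flag Schemes and the Pl\"ucker Cone}\label{sec-flag}

In this section, we collect the facts about Schubert schemes and their cones that will be needed, and we reduce the conjectures to the positivity of a quadratic form.

\subsection{The Pl\"ucker coordinates}
Let $G$ be a split, simply connected, semisimple group over $\Z$, with a split maximal torus, a Borel subgroup and a parabolic subgroup $T\subset B\subset P$. The $T$-fixed points of $\cX=G/P$ are indexed by the set $W^P$ of minimal coset representatives. For $v\in W^P$, the Schubert scheme $\cX_v$ has relative dimension $\ell(v)$, and the opposite Schubert scheme $\cX^v$ has codimension $\ell(v)$. For each $p$, either family gives a basis of $\mathrm{CH}^p(\cX)_\R=H^{2p}(X,\R)$. Both kinds of schemes have Bott--Samelson resolutions that are smooth over $\Z$ (see \cite[Part II, Ch.\ 13--14]{Ja}).

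Let $\varphi_v\in H^0(\cX,L)$ be a generator of the extremal weight space that does not vanish at $v$. It vanishes on $\cX_w$ unless $v\le w$, and on $\cX^w$ unless $v\ge w$. Its zero set in $\cX_v$ is the complement of the open cell. As in the theory of Hodge algebras \cite{DEP}, we put
\[
f_d:=\sum_{\ell(v)=d}\varphi_v\qquad(0\le d\le n).
\]
Then
\begin{equation}\label{triangular}
f_d|_{\cX_v}=0\ \ (d>\ell(v)),\qquad f_{\ell(v)}|_{\cX_v}=\varphi_v,\qquad f_d|_{\cX^v}=0\ \ (d<\ell(v)).
\end{equation}
In particular $f_{\ell(v)}$ has no zero on the open cell of $\cX_v$. Hence we obtain a morphism
\[
\pi=(f_0:\cdots:f_n):\cX\to\P^n_\Z,
\]
which is finite because $L$ is ample. We write $y_0,\dots,y_n$ for the coordinates of $\P^n$ and $\A^{n+1}$. For $I\subset\{0,\dots,n\}$, let $\P^I$ and $\A^I$ be the subspaces on which $y_d=0$ for $d\notin I$.

\subsection{The cone and its charts}
Let $C=\Spec\bigoplus_iH^0(\cX,L^i)$ be the affine cone. The $\varphi_v$ and $f_d$ are functions on $C$, and $f=(f_0,\dots,f_n):C\to\A^{n+1}$ is finite. Let $C_v\subset C$ be the cone over $\cX_v$. We stratify $C$ by the vertex and the subschemes
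\[
C_v^\circ=C_v\cap\{\varphi_v\ne0\}\cong\A^{\ell(v)}\times\Gm.
\]

For $u<v$, let $N$ be the intersection of $\cX_v$ with the opposite cell of $u$, lifted to $C$ by the condition $\varphi_u=1$. Let $\A^{\ell(u)}$ be the unipotent subgroup of $B$ that acts simply transitively on the cell of $u$. The chart of Kazhdan--Lusztig \cite[Lemma A.4]{KL} gives an isomorphism
\begin{equation}\label{chart}
\A^{\ell(u)}\times\Gm\times N\ \xrightarrow{\ \sim\ }\ C_v\cap\{\varphi_u\ne0\},\qquad(g,\zeta,\sigma)\mapsto\zeta\cdot g\sigma.
\end{equation}
The restriction of $\varphi_v$ to $C_v$ is invariant under the unipotent radical of $B$, so it equals $\zeta\varphi_v(\sigma)$ in this chart. A cocharacter of $T$ contracts $N$ to the point $u$, and $\varphi_v|_N$ is homogeneous of positive degree for this action.

The open subscheme $N^\circ=N\cap\{\varphi_v\ne0\}$ is smooth over $\Z$. It is a disjoint union of open Richardson schemes of $G/B$. By Deodhar's decomposition \cite{De}, it is therefore a disjoint union of locally closed products of copies of $\A^1$ and $\Gm$.

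\subsection{Reduction to primitive classes}
We use the arithmetic intersection theory of \cite{GS1}, \cite{GS2}. The curvature form of $x\in\hCH^p(\cX)_\R$ is denoted by $\theta(x)$. A real form $\eta$ of type $(p-1,p-1)$, compatible with conjugation, gives a class $a(\eta)$ with $\theta(a(\eta))=dd^c\eta$. Our normalizations are
\[
dd^c(-\log\|s\|^2)+\delta_{\mathrm{div}\,s}=\omega,\qquad\hdeg\,a(\eta)=\tfrac12\int_X\eta .
\]
A \emph{lift} of $\alpha\in H^{2p}(X,\R)$ is a class $x$ such that $\theta(x)$ represents $\alpha$. Two lifts differ by some $a(\eta)$.

Let $\Ar^p\subset\hCH^p(\cX)_\R$ consist of the classes whose curvature is harmonic for $\omega$. There is an exact sequence
\begin{equation}\label{arakelov}
0\to H^{2p-2}(X,\R)\xrightarrow{\ a\ }\Ar^p\to H^{2p}(X,\R)\to0
\end{equation}
(\cite[Proposition 6]{KM}). By \cite{Ku}, (HL) and (HI) are equivalent to the same statements for the spaces $\Ar^p$; see also \cite[Introduction]{KT}.

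For $2p\le n$, put $k=n-2p$ and
\[
\langle x,x'\rangle:=2\,\hdeg(xx'\hL^{k+1}).
\]
Let $\Prim^p\subset H^{2p}(X,\R)$ be the kernel of $L^{k+1}$. For $\alpha\in\Prim^p$, the harmonic representative $\theta_\alpha$ satisfies $\theta_\alpha\omega^{k+1}=0$ pointwise. By the pointwise Hodge--Riemann relations,
\[
\mu_\alpha:=(-1)^p\theta_\alpha^2\,\omega^k
\]
is a non-negative measure. Its mass $m(\alpha)$ is positive if $\alpha\ne0$.

\begin{definition}
For $\alpha\in\Prim^p$, let $q(\alpha):=(-1)^p\langle z,z\rangle$, where $z\in\Ar^p$ is a lift of $\alpha$.
\end{definition}

This is independent of $z$ because $\theta_\alpha\omega^{k+1}=0$.

\begin{proposition}\label{reduction}
If $q$ is positive definite on $\Prim^p$ for every $p\le n/2$, then \emph{(HL)} and \emph{(HI)} hold.
\end{proposition}

\begin{proof}
Let $k=n-2p\ge-1$, and let $x\in\Ar^p$ satisfy $\hL^{k+2}x=0$. Its cohomology class is $\alpha+L\beta$ with $\alpha$ and $\beta$ primitive, where $\alpha=0$ if $k=-1$. Choose a lift $z'\in\Ar^{p-1}$ of $\beta$. Then $z=x-\hL z'\in\Ar^p$ lifts $\alpha$, and
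\[
\hdeg(z^2\hL^{k+1})=\hdeg(x^2\hL^{k+1})+\hdeg(z'^2\hL^{k+3}).
\]
Hence $2(-1)^p\hdeg(x^2\hL^{k+1})=q(\alpha)+q(\beta)$, which is positive unless $\alpha=\beta=0$. In that case $x=a(\gamma)$ with $\gamma\in H^{2p-2}(X,\R)$ and $L^{k+2}\gamma=0$, so $x=0$ by the classical hard Lefschetz theorem. This proves (HI). It also shows that $\hL^{k+1}:\Ar^p\to\Ar^{n+1-p}$ is injective. The two spaces have the same dimension by (\ref{arakelov}), and (HL) follows.
\end{proof}

\section{Heights of Linear Sections}\label{sec-heights}

In this section, we fix $\alpha\in\Prim^p$ and compare $q(\alpha)$ with the height of $\alpha$ on a linear section of dimension $2p-1$. Our sections will have complex coefficients. We therefore also allow formal lifts $x+a(\eta)$ in which the real form $\eta$ need not be compatible with conjugation. The pairing extends to them by the rule $\langle a(\eta),x\rangle=\int_X\eta\,\theta(x)\,\omega^{k+1}$.

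\subsection{Cutting by hypersurfaces}
For a complex matrix $c=(c_{jd})$ with $0\le j\le k$ and $0\le d\le n$, put
\[
s_j=\sum_dc_{jd}f_d,\qquad Y_j=\{s_0=\cdots=s_{j-1}=0\},\qquad Y=Y_{k+1}.
\]
Let $\Delta_I(c)$ be the maximal minor on the set of columns $I$. We call $c$ \emph{regular} if every $\Delta_I(c)$ is nonzero and each $s_j$ vanishes transversally on $Y_j$. By Bertini's theorem, regular matrices form a dense Zariski open set.

Let $c$ be regular, and define
\[
\Gamma_j=\sum_{i<j}(-\log\|s_i\|^2)\,\delta_{Y_i}\,\omega^{k-i},\qquad
\langle x,x'\rangle_j=\langle x,x'\rangle-\int_X\Gamma_j\,\theta(x)\theta(x').
\]
The Poincar\'e--Lelong formula gives $dd^c\Gamma_j=\omega^{k+1}-\delta_{Y_j}\omega^{k+1-j}$. Therefore
\begin{equation}\label{variation}
\langle a(\eta),x\rangle_j=\int_{Y_j}\eta\,\theta(x)\,\omega^{k+1-j}.
\end{equation}

Since $\dim Y_j>2p-2$, the weak Lefschetz theorem gives $H_{2p-2}(Y_j)\cong H_{2p-2}(X)$. Under this isomorphism, the Poincar\'e dual of $L^{k+1-j}\alpha|_{Y_j}$ corresponds to that of $L^{k+1}\alpha=0$. Thus $\alpha|_{Y_j}$ is primitive, and in particular $\alpha|_Y=0$.

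Let $\theta_j$ be the harmonic representative of $\alpha|_{Y_j}$. It satisfies $\theta_j\omega^{k+1-j}=0$. By the $dd^c$-lemma on $Y_j$, there is a lift $z_j$ of $\alpha$ with $\theta(z_j)|_{Y_j}=\theta_j$. By (\ref{variation}), the number
\[
q_j:=(-1)^p\langle z_j,z_j\rangle_j
\]
does not depend on the choice of $z_j$. We have $q_0=q(\alpha)$.

\begin{definition}
The \emph{height} of $\alpha$ on the linear section given by $c$ is $h_\alpha(c):=q_{k+1}$.
\end{definition}

\begin{proposition}\label{cutting}
For $0\le j\le k$, the measure $\mu_j=(-1)^p\theta_j^2\omega^{k-j}$ on $Y_j$ is non-negative and has mass $m(\alpha)$. Moreover,
\[
q(\alpha)\ \ge\ h_\alpha(c)+\sum_{j=0}^k\int_{Y_j}(-\log\|s_j\|^2)\,d\mu_j .
\]
\end{proposition}

\begin{proof}
The form $\theta_j$ is pointwise primitive, so $\mu_j\ge0$. Its mass is $(-1)^p\int_X\alpha^2L^k=m(\alpha)$. By definition,
\[
q_j=(-1)^p\langle z_j,z_j\rangle_{j+1}+\int_{Y_j}(-\log\|s_j\|^2)\,d\mu_j .
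\]
Write $z_j=z_{j+1}+a(\eta)$. By (\ref{variation}) and $\theta_{j+1}\omega^{k-j}=0$,
\[
(-1)^p\langle z_j,z_j\rangle_{j+1}=q_{j+1}+(-1)^p\int_{Y_{j+1}}\eta\,dd^c\eta\;\omega^{k-j}.
\]
We now use \cite[Theorem 1.2]{Ku}. It says that on a compact K\"ahler manifold of dimension $e$, a real $(p-1,p-1)$-form $\eta$ with $\omega^{e+2-2p}dd^c\eta=0$ satisfies $(-1)^p\int\eta\,dd^c\eta\;\omega^{e+1-2p}\ge0$. Here $e=n-j-1$, and $dd^c\eta=\theta_j-\theta_{j+1}$ is killed by $\omega^{k+1-j}$ on $Y_{j+1}$. So the last integral term is non-negative, and we sum over $j$.
\end{proof}

\subsection{Plurisubharmonicity}
The next statement is a case of the known positivity of biextension metrics (see \cite{PP}). We include a proof in order to fix the sign.

\begin{proposition}\label{psh}
The function $h_\alpha$ is plurisubharmonic on the set of regular matrices.
\end{proposition}

\begin{proof}
Let $c$ vary holomorphically over a small disc with coordinate $t$, and let $g:\cY\to D$ be the family of the $Y$'s. Fix a lift $z$ and put $\theta=\theta(z)$. The Green operators of the fibres depend smoothly on $t$. So there is a smooth real form $\eta$ on $\cY$ such that $\Theta=\theta+dd^c\eta$ restricts to zero on each fibre. By (\ref{variation}),
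\[
(-1)^ph_\alpha=\langle z,z\rangle-\int_X\Gamma_{k+1}\theta^2+g_*(2\eta\theta+\eta\,dd^c\eta).
\]
On $X\times D$ we have $dd^c\Gamma_{k+1}=\omega^{k+1}-\delta_{\cY}$, and $\omega^{k+1}\theta^2=0$ for degree reasons. Hence $dd^ch_\alpha=(-1)^pg_*(\Theta^2)$.

Modulo $dt\wedge d\bar t$, write $\Theta=d\bar t\wedge\sigma+dt\wedge\bar\sigma$ with $\sigma$ of type $(p,p-1)$. Since $d\Theta=0$, the restriction of $\sigma$ to a fibre $Y$ is closed. Its class is primitive, because $H^{2p+1}(Y)$ is dual to $H^{2p-3}(Y)=H^{2p-3}(X)=0$. The Hodge--Riemann relations now give
\[
dd^ch_\alpha=2\,\bigl(\sqrt{-1}\,dt\wedge d\bar t\bigr)\cdot(-1)^{p-1}\sqrt{-1}\int_Y\sigma\wedge\bar\sigma\ \ge\ 0.\qedhere
\]
\end{proof}

\subsection{Biextensions}\label{sub-biext}
Suppose that $\alpha$ is rational. Represent it by a rational combination $Z^+$ of the $\cX^u$ with $\ell(u)=p$, and also by a rational combination $Z^-$ of the $\cX_v$ with $\ell(v)=n-p$. Let $I_0=\{p,\dots,n-p\}$. By (\ref{triangular}),
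\begin{equation}\label{disjoint}
\pi(|Z^+|\cap|Z^-|)\subset\P^{I_0}.
\end{equation}
Since $\Delta_{I_0}(c)\neq0$, the section $Y$ meets $Z^+$ and $Z^-$ properly, and the cycles $Z^\pm\cdot Y$ are disjoint. They are homologically trivial on $Y$. Their archimedean height pairing is
\[
\langle Z^+\!\cdot Y,Z^-\!\cdot Y\rangle_\infty=\int_{Z^-\cdot Y}g^+,
\]
where $g^+$ is a Green form for $Z^+\!\cdot Y$ with zero curvature. For $p=0$ we have $Y=\emptyset$, and the pairing is zero.

\begin{lemma}\label{formula}
$h_\alpha(c)=m(\alpha)\log|\Delta_{I_0}(c)|^2+(-1)^p\langle Z^+\!\cdot Y,Z^-\!\cdot Y\rangle_\infty$.
\end{lemma}

\begin{proof}
Choose lifts $x^\pm=(Z^\pm,g^\pm)$ with $\theta(x^+)|_Y=0$. By (\ref{variation}), $(-1)^ph_\alpha(c)=\langle x^+,x^-\rangle_{k+1}$. The cycles $Z^\pm$ meet properly over $\Z$, so $x^+x^-=(R,g^+*g^-)$ with $R=Z^+\cdot Z^-$. The formula for $dd^c\Gamma_{k+1}$ gives
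\[
\langle x^+,x^-\rangle_{k+1}=\Bigl(2\,\hdeg(\hL^{k+1}|R)-\int_{R(\C)}\Gamma_{k+1}\Bigr)+\int_Yg^+*g^-.
\]
The last integral is the archimedean pairing. The expression in parentheses is $\log|\mathrm{Res}_R(s_0,\dots,s_k)|^2$, where $\mathrm{Res}_R$ is the resultant on $R$; it does not depend on the metric (see \cite[\S4.3]{BGS}). By (\ref{disjoint}), $\pi_*R$ is $\int_X\alpha^2L^k=(-1)^pm(\alpha)$ times $\P^{I_0}_\Z$. The resultant on $\P^{I_0}_\Z$ is $\pm\Delta_{I_0}(c)$, and the lemma follows from the projection formula.
\end{proof}

Every real mixed Hodge structure carries Deligne's operator $\delta=\sum_{a,b\ge1}\delta_{-a,-b}$. It is functorial, and it vanishes exactly when the structure splits over $\R$. A \emph{biextension} $V$ is a mixed Hodge structure whose graded pieces are $\Q(0)$, a structure of weight $-1$, and $\Q(1)$. Its height $\Ht(V)$ is the real number given by $\delta:\mathrm{Gr}^W_0\to W_{-2}$.

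For $p\ge1$, pull back $H^{2p-1}(Y\setminus|Z^+|,|Z^-|)(p)$ along the class of $Z^+\!\cdot Y$, and push it out along integration over $Z^-\!\cdot Y$. The result is a biextension $V_c$ with middle piece $H^{2p-1}(Y)(p)$. By Hain \cite[\S3]{Ha},
\begin{equation}\label{hain}
\langle Z^+\!\cdot Y,Z^-\!\cdot Y\rangle_\infty=\text{const}\cdot\Ht(V_c),
\end{equation}
where the constant depends only on $p$.

\section{Weighted Limits and Tate Motives}\label{sec-motives}

In this section, we realize the $V_c$ by a motive over $\Z$ and show that its limit under a weighted rescaling is a Tate motive. We assume that $p\ge1$ and that $\alpha$ is rational.

For a scheme $Z$ of finite type over $\Z$, let $\DM(Z)$ be the category of constructible Beilinson motives, with its six operations \cite{CD}. A set of objects \emph{generates} the smallest thick subcategory that contains all their Tate twists. An object is \emph{Tate} if it lies in the subcategory generated by $\Q_Z$. On a stratified scheme, an object is \emph{stratified Tate} if its $*$-restriction to each stratum is Tate (cf.\ \cite{SW}, \cite{RS}).

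\subsection{The limit functors}
Let $\mathcal K$ be the Kummer motive on $\Gm$. It is the extension of $\Q$ by $\Q(1)$ given by the coordinate $t$. Fix an integer $l\ge0$ and put $\Log_l=\mathrm{Sym}^l(\mathcal K)(-l)$. Let a torus act on $Z$. For a cocharacter $\lambda$, let $\act_\lambda:\Gm\times Z\to Z$ be the action map. Let $j$ and $i$ be the inclusions of $\Gm\times Z$ and $\{0\}\times Z$ into $\A^1\times Z$. Following the specialization of Verdier \cite{Ve} and the construction of Beilinson \cite{Be}, we set
\[
\chi_\lambda F=i^*j_*\act_\lambda^*F,\qquad\Psi_\lambda F=i^*j_*(\act_\lambda^*F\otimes\Log_l).
\]
These triangulated functors have the following properties.
\begin{itemize}
\item[(a)] They commute with equivariant smooth pullback and equivariant proper pushforward, by base change.
\item[(b)] Since $\Log_l$ is Tate, $\Psi_\lambda F$ lies in the subcategory generated by $\chi_\lambda F$.
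\item[(c)] If $\act_\lambda^*F\cong\pr^*F$, then $\chi_\lambda F$ is an extension of $F(-1)[-1]$ by $F$.
\item[(d)] Let $Z$ be a torus acting on itself, and let $F$ be supported on $\{Q=0\}$. Then $\Psi_\lambda F$ is supported on the zero set of the initial form of $Q$, that is, of the lowest coefficient in $t$ of $Q(\lambda(t)c)$.
\end{itemize}

Let $\bM$ be the split torus over $\Z$ of $(k+1)\times(n+1)$ matrices with invertible entries, multiplied entry by entry. Let $\bS\subset\bM$ be the open subscheme on which $\Delta=\prod_I\Delta_I$ is invertible. Choose a basis $\nu_1,\dots,\nu_r$ of the cocharacter lattice of $\bM$ such that, for $0\le i\le n$, the cocharacter $\nu_{i+1}(t)$ multiplies column $n-i$ by $t^{-1}$. For an integer $K\ge0$, define the weights
\[
\lambda_1=\nu_1,\qquad\lambda_i=\nu_i+K\lambda_{i-1}\quad(2\le i\le r).
\]

\subsection{The motive of the biextension}
Let $g:\cY\to\bS$ be the family of linear sections. The scheme $\cY$ is open in a vector bundle over $\cX$, so it is smooth over $\Z$. The same holds for its base change to any Bott--Samelson scheme. Using Gysin maps from these schemes, the class of $Z^+$ and integration over $Z^-$ define morphisms
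\[
\Q_\bS\xrightarrow{\ Z^+\ }g_*\Q(p)[2p]\xrightarrow{\ Z^-\ }\Q_\bS(1)[2].
\]
The first is supported on the preimage of $|Z^+|$ in $\cY$. The second factors through restriction to the preimage of $|Z^-|$. These preimages are disjoint over $\Z$ by (\ref{disjoint}). So the first morphism lifts canonically to the homotopy fibre of the second. Let $\cB$ be the cone of this lift, extended by zero from $\bS$ to $\bM$. By construction:
\begin{itemize}
\item $\cB|_\bS$ lies in the subcategory generated by $\Q_\bS$ and $g_*\Q$;
\item at a regular matrix $c\in\bS(\C)$, the cohomology in degree $-1$ of the Hodge realization of $\cB$ is $V_c$.
\end{itemize}

\begin{proposition}\label{tate limit}
For all $K$ and $l$, the motive $\Psi_{\lambda_r}\cdots\Psi_{\lambda_1}\cB$ is Tate on $\bM$.
\end{proposition}

We give the proof at the end of the section, after three lemmas. The first is Springer's contraction lemma \cite{Sp} in the motivic setting.

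\subsection{Limits on the cone}

\begin{lemma}\label{contraction}
Let $\Sigma$ be the spectrum of a finitely generated, non-negatively graded ring whose degree zero part is $\Z$, and let $o:\Spec\Z\to\Sigma$ be its vertex. Let $J:\Sigma^\circ\to\Sigma$ be a $\Gm$-stable open subscheme. Then $o^*J_*\Q$ is the direct image of $\Q_{\Sigma^\circ}$ on $\Spec\Z$.
\end{lemma}

\begin{proof}
Let $F$ be the homotopy fibre of $J_*\Q\to o_*o^*J_*\Q$. We must show that every morphism $\gamma:E\to F$, with $E$ pulled back from $\Spec\Z$, is zero. The action extends to a map $b:\A^1\times\Sigma\to\Sigma$. The object $b^*F$ vanishes over $0\in\A^1$, and over $\Gm$ it is identified with $\pr^*F$ by equivariance. This gives a morphism $b^*F\to\pr^*F$. Its composite with $b^*\gamma$ restricts to $\gamma$ over $1$ and to zero over $0$. Homotopy invariance gives $\gamma=0$.
\end{proof}

Let $j_v:C_v^\circ\to C$ be the inclusion. Consider the weighted degeneration
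\[
D_v=\{(\xi,y,t)\in C_v\times\A^2\mid\varphi_v(\xi)=yt\},
\]
and let $J:\{yt\ne0\}\to D_v$ be the open inclusion. As a set, the fibre $\{t=0\}$ is $(C_v\setminus C_v^\circ)\times\A^1$. We stratify it by the products of strata of $C$ with $\{y=0\}$ and $\{y\ne0\}$.

\begin{lemma}\label{strata}
The objects $j_{v*}\Q$ and $(J_*\Q)|_{t=0}$ are stratified Tate.
\end{lemma}

\begin{proof}
Let $u<v$, and use the chart (\ref{chart}). The direct image of $\Q_{N^\circ}$ on $\Spec\Z$ is Tate. For the direct image with compact support this follows from Deodhar's decomposition, and the other case follows by duality because $N^\circ$ is smooth.

In the chart, $j_{v*}\Q$ is pulled back from the direct image of $\Q$ under $N^\circ\to N$, by smooth base change. By Lemma \ref{contraction}, its restriction to $C_u^\circ$ is Tate. At the vertex, we apply Lemma \ref{contraction} to $C_v^\circ\subset C_v$. This proves the first claim.

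On $\{y\ne0\}$ the coordinate $t$ is determined by $\xi$ and $y$. There $J$ is the product of $C_v^\circ\to C_v$ with $\Gm$, so the first claim covers the strata with $y\neq0$.

For the strata with $y=0$, replace $y$ by $y/\zeta$ in the chart. Then
\[
D_v\cap\{\varphi_u\ne0\}\cong\A^{\ell(u)}\times\Gm\times\Sigma,\qquad\Sigma=\{(\sigma,y,t)\in N\times\A^2\mid\varphi_v(\sigma)=yt\}.
\]
Double the grading of $N$, and give both $y$ and $t$ half the resulting degree of $\varphi_v$. This grading contracts $\Sigma$ to $(u,0,0)$, and the open set $\{yt\ne0\}$ is $N^\circ\times\Gm$. Lemma \ref{contraction} shows that $J_*\Q$ is Tate on $C_u^\circ\times\{y=t=0\}$. Over the vertex of $C$ we argue in the same way with $\Sigma=D_v$, giving $\xi$ degree $2$ and $y,t$ degree $1$. In that case the open set is $C_v^\circ\times\Gm$.
\end{proof}

The stratified Tate objects on $C$ are generated by the $j_{v!}\Q$ and the constant motive at the vertex. By Lemma \ref{strata} and induction on $\ell(v)$, we may use the $j_{v*}\Q$ in place of the $j_{v!}\Q$.

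For $1\le i\le n+1$, the cocharacter $\lambda_i$ rescales the columns of a matrix. Let it act on $\A^{n+1}$ and $\P^n$ by the inverse scalings, so that the equation $cy=0$ is preserved. With $d=n+1-i$, it multiplies $y_d$ by $t$, fixes $y_0,\dots,y_{d-1}$, and multiplies the later coordinates by powers of $t$.

\begin{lemma}\label{toric}
The motive $\Psi_{\lambda_{n+1}}\cdots\Psi_{\lambda_1}(\pi_*\Q)$ on $\P^n$ lies in the subcategory generated by the $\Q_{\P^I}$.
\end{lemma}

\begin{proof}
We first work on the cone. For $-1\le d\le n$, let $\cT_d\subset\DM(\A^{d+1}\times\A^{n-d})$ be generated by the objects
\[
E_{S,I}=\bigl((f_0,\dots,f_d)|_S\bigr)_*\Q_S\ \boxtimes\ \Q_{\A^I}.
\]
Here $I\subset\{d+1,\dots,n\}$, and $S$ is the vertex or a stratum $C_v^\circ$ with $\ell(v)\le d$. We have $f_*\Q_C\in\cT_n$, and $\cT_{-1}$ is generated by the $\Q_{\A^I}$.

We claim that $\Psi_\lambda$ maps $\cT_d$ to $\cT_{d-1}$, where $\lambda=\lambda_{n+1-d}$. By (b), it suffices to show that $\chi_\lambda E_{S,I}\in\cT_{d-1}$. The factor $\Q_{\A^I}$ is invariant under scaling and is unaffected by the functor, so only the scaling of $y_d$ matters.

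Suppose that $S$ is the vertex, or that $S=C_v^\circ$ with $\ell(v)<d$. Then $f_d=0$ on $S$. So $E_{S,I}$ is invariant and is already a generator of $\cT_{d-1}$, and (c) applies.

Suppose that $S=C_v^\circ$ with $\ell(v)=d$. Then $f_d=\varphi_v$ on $C_v$ by (\ref{triangular}), and the later $f_e$ vanish there. The map
\[
D_v\to\A^{d+1}\times\A^1,\qquad(\xi,y,t)\mapsto(f_0(\xi),\dots,f_{d-1}(\xi),y,t)
\]
is finite, being a base change of $(f_0,\dots,f_d):C_v\to\A^{d+1}$. The pullback of the first factor of $E_{S,I}$ under the action map is the direct image of $\Q$ from $\{yt\ne0\}\subset D_v$. By proper base change, $\chi_\lambda$ sends this factor to the direct image of $(J_*\Q)|_{t=0}$. By Lemma \ref{strata}, the latter object is stratified Tate. It therefore lies in the subcategory generated by the external products of $\Q_{\A^1}$ or $\Q_{\{0\}}$ with the $j_{u*}\Q$ for $u<v$, or with the constant motive at the vertex. Their direct images give generators of $\cT_{d-1}$. This proves the claim.

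Thus $\Psi_{\lambda_{n+1}}\cdots\Psi_{\lambda_1}(f_*\Q_C)$ is Tate on each torus orbit of $\A^{n+1}$. On $\A^{n+1}\setminus\{0\}$ it is the pullback of the motive in the statement, by (a). The projection to $\P^n$ has a section over each torus orbit. So the motive in the statement is stratified Tate for the torus orbits of $\P^n$, and such objects are generated by the $\Q_{\P^I}$.
\end{proof}

\subsection*{Proof of Proposition \ref{tate limit}}
The incidence scheme $\{cy=0\}\subset\P^n\times\bM$ is smooth over $\P^n$ and proper over $\bM$. Let $\mathcal R:\DM(\P^n)\to\DM(\bM)$ be pullback to it followed by pushforward. Then $g_*\Q=\mathcal R(\pi_*\Q)|_\bS$. By (a), the functors $\Psi_{\lambda_i}$ with $i\le n+1$ commute with $\mathcal R$. They also commute with restriction to $\bS$, which is stable under column scalings.

Over $\bS$, the scheme $\{y\in\P^I\mid cy=0\}$ is empty or a projective bundle, because all maximal minors are invertible. So $\mathcal R(\Q_{\P^I})|_\bS$ is Tate. By Lemma \ref{toric} and (b), (c), the motive $F=\Psi_{\lambda_{n+1}}\cdots\Psi_{\lambda_1}\cB$ is therefore Tate on $\bS$. By localization, $F$ lies in the subcategory generated by $\Q_\bM$ and objects supported on $\{\Delta=0\}$.

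The remaining functors preserve Tate objects, by (b) and (c). By (d), they send an object supported on $\{\Delta=0\}$ to one supported on the zero set of the iterated initial form of $\Delta$. Each minor is homogeneous for the column scalings, so its iterated initial form is homogeneous for all the $\lambda_i$. That initial form is thus a single term of the minor, and its coefficient is $\pm1$. This is a unit on $\bM$, so the object is zero. \qed

\section{Limit Heights and Positivity}\label{sec-final}

In this section, we convert Proposition \ref{tate limit} into a statement about $h_\alpha$ and prove the main theorem.

\subsection{Limit heights}
We use the following published results.
\begin{itemize}
\item[(F1)] Base change from $\Z$ to $\C$ \cite{CD} and the Hodge realization of constructible motives in mixed Hodge modules \cite{Tu} commute with the six operations.
\item[(F2)] Let $\cV$ be an admissible variation of mixed Hodge structure on the complement of a normal crossing divisor $t_1\cdots t_r=0$, near a point $o$ where all $t_i$ vanish. After a cover $t_i\mapsto t_i^e$ that makes the monodromies unipotent, it has a limit mixed Hodge structure $V_\infty$ at $o$ relative to these coordinates. This is also the limit along the curve $t_1=\cdots=t_r=t^e$. The semisimple parts of the monodromies act on $V_\infty$. The summand $V_\infty^1$ on which they act trivially is the stalk at $o$ of the iterated unipotent nearby cycles of $\cV$ (\cite{Ka}, \cite[\S3]{Sa}). The unipotent nearby cycle functor is exact on such variations, and it is the colimit over $l$ of $i^*j_*(-\otimes\Log_l)$ (\cite{Be}, \cite{Sa}).
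\item[(F3)] Let $\cV$ be an admissible variation of biextensions on a punctured disc, with unipotent monodromy and limit $V_\infty$ relative to $t$. Then $\Ht(\cV_t)-\kappa\log|t|$ converges as $t\to0$, for some real $\kappa$. The limit is described by Deligne's grading of $W$ on $V_\infty$, which is functorial and preserves the Hodge bigrading. If $e_0\in V_\infty$ is the lift of the generator of $\mathrm{Gr}_0^W$ given by this grading, the limit is the component of $\delta(e_0)$ in $W_{-2}$, where $\delta$ is the operator of $V_\infty$ (\cite{Pe}, \cite{BP}; see also \cite[\S3]{BGP}).
\end{itemize}
In (F3), $e_0$ has type $(0,0)$ and $W_{-2}$ has type $(-1,-1)$. Hence the limit is zero if $\delta_{-1,-1}(e_0)=0$.

\begin{lemma}\label{no kummer}
Let $M$ be a Tate motive on $\Spec\Z$. Then $\delta_{-1,-1}=0$ on every subquotient of every cohomology group of its Hodge realization.
\end{lemma}

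\begin{proof}
The motivic cohomology group $H^i(\Spec\Z,\Q(b))$ vanishes for $b<0$, and for $b=0$ unless $i=0$. So $M$ has a weight filtration whose graded pieces are sums of shifts of the $\Q(a)$. It induces the weight filtration on the cohomology of the realization (cf.\ \cite{DG}). The group also vanishes for $b=1$ and all $i$, because $\Z^\times$ is finite and $\mathrm{Pic}(\Z)=0$. Thus the extension between any two consecutive graded pieces of $M$ is split. The realization therefore has Hodge--Tate cohomology with every $W_{2a}/W_{2a-4}$ split, which gives $\delta_{-1,-1}=0$. This property passes to subquotients by functoriality.
\end{proof}

\begin{proposition}\label{limit height}
Let $\alpha\in\Prim^p$ be rational. There is a cocharacter $c(t)$ of $\bM$ such that $c(t)$ is regular for all but finitely many $t\in\C^\times$ and, for some $\kappa\in\R$,
\[
\lim_{t\to0}\ \bigl(h_\alpha(c(t))-\kappa\log|t|\bigr)=0.
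\]
\end{proposition}

\begin{proof}
Let $U\subset\bS(\C)$ be a dense Zariski open set of regular matrices. If $p\ge1$, we take $U$ small enough that the cohomology sheaves of the Hodge realization of $\cB$ are admissible variations on it. Let $Q\ne0$ be a Laurent polynomial that vanishes outside $U$.

Order the characters of $\bM$ lexicographically by their pairings with $\nu_1,\dots,\nu_r$. Choose $K$ so large that the following holds for $Q$ and for each minor: the smallest character that occurs has, for every $i$, the smallest pairing with $\lambda_i$. Put
\[
\Lambda(t_1,\dots,t_r,c)=\lambda_1(t_1)\cdots\lambda_r(t_r)\,c.
\]
Then $Q\circ\Lambda$ is a monomial in the $t_i$ times a regular function on $\A^r\times\bM$ that is nonzero at $o=(0,1)$. So $\Lambda$ maps a Zariski neighbourhood of $o$, with the divisor $t_1\cdots t_r=0$ removed, into $U$.

Set $c(t)=\Lambda(t^e,\dots,t^e,1)$ with $e$ sufficiently divisible. Then $Q(c(t))$ is not identically zero, and $\Delta_{I_0}(c(t))=\pm t^b(1+O(t))$ for some integer $b$. By Lemma \ref{formula}, this settles the case $p=0$. For $p\ge1$ it remains, by (\ref{hain}), to show that the limit in (F3) vanishes for the variation $V_{c(t)}$.

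Let $V_\infty$ be the limit at $o$ of the pullback of the family $V_c$ under $\Lambda$. By smooth base change, $\Psi_{\lambda_r}\cdots\Psi_{\lambda_1}\cB$ is obtained from $\Lambda^*\cB$ by applying $i^*j_*(-\otimes\Log_l)$ successively in $t_1,\dots,t_r$. Let $M_l$ be its restriction to the unit section of $\bM$. By (F1) and (F2), $V_\infty^1$ is the colimit over $l$ of the groups $H^{-1}$ of the Hodge realizations of the $M_l$. Being finite-dimensional, it is a quotient of one of them. Each $M_l$ is a Tate motive on $\Spec\Z$ by Proposition \ref{tate limit}. Lemma \ref{no kummer} gives $\delta_{-1,-1}=0$ on $V_\infty^1$.

The semisimple parts of the monodromies fix the generator of $\mathrm{Gr}^W_0$. By functoriality they fix $e_0$, so $e_0\in V_\infty^1$. Hence $\delta_{-1,-1}(e_0)=0$, and the limit vanishes.
\end{proof}

\subsection{Positivity}
For $p=0$,  the function $h_\alpha$ is the logarithm of a Chow form. In that case the argument below is the familiar comparison between a Mahler measure and a leading coefficient (cf.\ \cite{BGS}).

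\begin{theorem}\label{main}
Suppose that $\|\varphi_v\|\le1$ on $X$ for all $v\in W^P$, and put $\rho=-\log\max_v\|\varphi_v\|^2$. Then, for every $p\le n/2$ and every nonzero $\alpha\in\Prim^p$,
\[
q(\alpha)\ \ge\ \int_X\rho\,d\mu_\alpha\ >\ 0.
\]
Consequently \emph{(HL)} and \emph{(HI)} hold in every codimension.
\end{theorem}

\begin{proof}
First let $\alpha$ be rational, and take $c(t)$ and $\kappa$ from Proposition \ref{limit height}. The function
\[
H(t)=h_\alpha(c(t))-\kappa\log|t|
\]
is defined outside a finite subset of $\C$, and it is subharmonic there by Proposition \ref{psh}. It is bounded above near each missing point of $\C^\times$ by Proposition \ref{cutting}, and it tends to $0$ at the origin. So it extends to a subharmonic function on $\C$ with $H(0)=0$. By the sub-mean value inequality, there is a $t$ with $|t|=1$ such that $c=c(t)$ is regular and $h_\alpha(c)\ge0$.

All entries of this matrix have absolute value one. With $b=|W^P|$, we get
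\[
-\log\|s_j\|^2\ \ge\ \rho-\log b^2\ \ge\ -\log b^2.
\]
In Proposition \ref{cutting}, use the first bound for $j=0$ and the second for $j\ge1$. This gives
\[
q(\alpha)\ \ge\ \int_X\rho\,d\mu_\alpha-(k+1)\,m(\alpha)\log b^2.
\]
Now apply this inequality to the tensor power $L^e$, whose extremal coordinates are the $\varphi_v^e$. The left side and the integral are multiplied by $e^{k+1}$. The mass $m(\alpha)$ is multiplied only by $e^k$, and $b$ is unchanged. Letting $e\to\infty$, we obtain $q(\alpha)\ge\int\rho\,d\mu_\alpha$. The space $\Prim^p$ is defined over $\Q$, so this inequality extends to all $\alpha$ by continuity.

The set $\{\|\varphi_v\|=1\}$ has empty interior, because $dd^c(-\log\|\varphi_v\|^2)=\omega$ near it. Hence $\rho>0$ on a dense open set. For $\alpha\ne0$, the measure $\mu_\alpha$ has a continuous density that is not identically zero, so the integral is positive. The last assertion follows from Proposition \ref{reduction}.
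\end{proof}

The \emph{standard metric} on $L$ is the one that is invariant under the standard maximal compact subgroup of $G(\C)$ and gives each $\varphi_v$ norm one at $v$.

\begin{corollary}\label{invariant}
Suppose that the metric on $L$ is invariant under the maximal compact subgroup of $T(\C)$, and that each $T$-fixed point of $\cX$ has non-negative height. Then \emph{(HL)} and \emph{(HI)} hold. This applies to the standard metric and to every arithmetically ample metric with this invariance.
\end{corollary}

\begin{proof}
The open set $\{\varphi_v\ne0\}$ is an affine space, and a cocharacter of $T$ contracts it to $v$. The function $-\log\|\varphi_v\|$ is plurisubharmonic there and invariant under the compact torus. The sub-mean value inequality on orbit closures shows that it attains its minimum at $v$. Since $\varphi_v$ generates the fibre of $L$ at $v$ over $\Z$, this minimum is the height of $v$. Thus $\|\varphi_v\|\le1$, and Theorem \ref{main} applies. The heights in question are zero for the standard metric, and they are non-negative for an arithmetically ample one.
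\end{proof}

\begin{remark}
Some condition on the size of the metric is necessary. Multiplying all norms by $e^{\tau}$ subtracts $2(k+1)\tau\,m(\alpha)$ from $q(\alpha)$, so (HI) fails for large $\tau$. The opposite limit $\tau\to-\infty$ is the case treated in \cite{KM} and \cite{Ta}.
\end{remark}

\subsection{Examples}

\begin{example}[Grassmannians with weighted metrics]
Let $\cX$ be the Grassmannian of $d$-planes in $N$-space, with $L=\mathcal O(1)$ and Pl\"ucker coordinates $\varphi_\lambda$ indexed by the $d$-element subsets $\lambda$. Take real weights $w_1,\dots,w_N$ and $a$, and put $w_\lambda=a+\sum_{i\in\lambda}w_i$ as in \cite{AM}. The formula
\[
\|s\|^2=\frac{|s|^2}{\sum_\lambda e^{2w_\lambda}|\varphi_\lambda|^2}
\]
defines a torus invariant metric for which the fixed point $\lambda$ has height $w_\lambda$. So (HL) and (HI) hold whenever all $w_\lambda\ge0$. When all weights are zero, this is the metric studied in \cite{KT}.
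\end{example}

\begin{example}[$\P^1\times\P^1$]
Let $L=\mathcal O(1,1)$ carry its standard metric. Let $\alpha$ be the difference of the two rulings, so that $p=1$, $k=0$ and $m(\alpha)=2$. In affine coordinates $(\xi,\xi')$, the linear section is the curve
\[
c_0+c_1(\xi+\xi')+c_2\xi\xi'=0.
\]
In the coordinate $\xi$ on this curve,
\[
Z^+\!\cdot Y=(\infty)-(-c_1/c_2),\qquad Z^-\!\cdot Y=(0)-(-c_0/c_1).
\]
Their archimedean pairing is $-\log|1-c_0c_2/c_1^2|^2$. Lemma \ref{formula} gives
\[
h_\alpha(c)=\log|c_1^2-c_0c_2|^2.
\]
This function is plurisubharmonic. Both terms have coefficient $\pm1$, in agreement with Proposition \ref{limit height}. Since $\P^1$ has height $1/2$, we find $q(\alpha)=2$, while the lower bound of Theorem \ref{main} is $4(1-\log2)\approx1.23$.
\end{example}

\begin{thebibliography}{BGS}

\bibitem[AM]{AM} H. Abe and T. Matsumura, \emph{Equivariant cohomology of weighted Grassmannians and weighted Schubert classes}, Int. Math. Res. Not. (2015).

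\bibitem[Be]{Be} A. Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes in Math. 1289, Springer, 1987.

\bibitem[BGS]{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994).

\bibitem[BP]{BP} P. Brosnan and G. Pearlstein, \emph{Jumps in the Archimedean height}, Duke Math. J. 168 (2019).

\bibitem[BGP]{BGP} J. I. Burgos Gil, S. Goswami and G. Pearlstein, \emph{Height pairing on higher cycles and mixed Hodge structures}, Proc. London Math. Soc. 125 (2022).

\bibitem[CD]{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[DEP]{DEP} C. De Concini, D. Eisenbud and C. Procesi, \emph{Hodge algebras}, Ast\'erisque 91 (1982).

\bibitem[DG]{DG} P. Deligne and A. Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

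\bibitem[De]{De} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985).

\bibitem[Fa]{Fa} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).

\bibitem[GS1]{GS1} H. Gillet and C. Soul\'e, \emph{Arithmetic intersection theory}, Publ. Math. IH\'ES 72 (1990).

\bibitem[GS2]{GS2} H. Gillet and C. Soul\'e, \emph{Arithmetic analogs of the standard conjectures}, in Motives, Proc. Sympos. Pure Math. 55, Part 1, 1994.

\bibitem[Ha]{Ha} R. Hain, \emph{Biextensions and heights associated to curves of odd genus}, Duke Math. J. 61 (1990).

\bibitem[Hr]{Hr} P. Hriljac, \emph{Heights and Arakelov's intersection theory}, Amer. J. Math. 107 (1985).

\bibitem[Ja]{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Ka]{Ka} M. Kashiwara, \emph{A study of variation of mixed Hodge structure}, Publ. RIMS 22 (1986).

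\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \emph{Representations of Coxeter groups and Hecke algebras}, Invent. Math. 53 (1979).

\bibitem[KT]{KT} A. Kresch and H. Tamvakis, \emph{Standard conjectures for the arithmetic Grassmannian $G(2,N)$ and Racah polynomials}, Duke Math. J. 110 (2001).

\bibitem[Ku]{Ku} K. K\"unnemann, \emph{Some remarks on the arithmetic Hodge index conjecture}, Compositio Math. 99 (1995).

\bibitem[KM]{KM} K. K\"unnemann and V. Maillot, \emph{Th\'eor\`emes de Lefschetz et de Hodge arithm\'etiques pour les vari\'et\'es admettant une d\'ecomposition cellulaire}, Progr. Math. 171, Birkh\"auser, 2000.

\bibitem[Mo]{Mo} A. Moriwaki, \emph{Hodge index theorem for arithmetic cycles of codimension one}, Math. Res. Lett. 3 (1996).

\bibitem[Pe]{Pe} G. Pearlstein, \emph{$SL_2$-orbits and degenerations of mixed Hodge structure}, J. Differential Geom. 74 (2006).

\bibitem[PP]{PP} G. Pearlstein and C. Peters, \emph{Differential geometry of the mixed Hodge metric}, Comm. Anal. Geom. 27 (2019).

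\bibitem[RS]{RS} T. Richarz and J. Scholbach, \emph{The intersection motive of the moduli stack of shtukas}, Forum Math. Sigma 8 (2020).

\bibitem[Sa]{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[SW]{SW} W. Soergel and M. Wendt, \emph{Perverse motives and graded derived category $\mathcal O$}, J. Inst. Math. Jussieu 17 (2018).

\bibitem[So]{So} C. Soul\'e, \emph{Hermitian vector bundles on arithmetic varieties}, Proc. Sympos. Pure Math. 62, Part 1, 1997.

\bibitem[Sp]{Sp} T. A. Springer, \emph{A purity result for fixed point varieties in flag manifolds}, J. Fac. Sci. Univ. Tokyo 31 (1984).

\bibitem[Ta]{Ta} Y. Takeda, \emph{A relation between standard conjectures and their arithmetic analogues}, arXiv:alg-geom/9608003.

\bibitem[Tu]{Tu} S. Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, Compositio Math. 161 (2025).

\bibitem[Ve]{Ve} J.-L. Verdier, \emph{Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee}, Ast\'erisque 101--102 (1983).

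\bibitem[Zh]{Zh} S.-W. Zhang, \emph{Standard conjectures and height pairings}, arXiv:2009.07089.

\end{thebibliography}

\end{document}
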